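\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Global well-posedness and scattering for the defocusing Hartree equation when $s > \gamma/2 - 1$ via a multi-layer linear-nonlinear decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We show that the defocusing Hartree equation with potential $|x|^{-\gamma}$, $2 < \gamma < \min(4,d)$, is globally well-posed and scattering in $H^{s}(\R^{d})$ for every $d \geq 3$ and every $s$ above the scaling exponent $\gamma/2 - 1$. The data may be large and need not be radial. The proof uses a linear-nonlinear splitting of the equation, loosely analogous to the decomposition of \cite{D1}, with the long range part of the Hartree potential placed in the linear part.

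\section{Introduction}
The subject of this paper is the defocusing Hartree equation
\begin{equation}\label{H}
\begin{aligned}
i u_{t} + \Delta u &= (|x|^{-\gamma} \ast |u|^{2}) u, \\
u(0,x) &= u_{0}(x) \in H^{s}(\R^{d}),
\end{aligned}
\end{equation}
where $d \geq 3$ and $2 < \gamma < \min(4,d)$. If $u$ is a solution then so is
\begin{equation}\label{scale}
u^{\lambda}(t,x) = \lambda^{-\frac{d + 2 - \gamma}{2}} u\Big(\frac{t}{\lambda^{2}}, \frac{x}{\lambda}\Big), \qquad \| u^{\lambda}(0) \|_{\dot{H}^{\sigma}} = \lambda^{s_{c} - \sigma} \| u_{0} \|_{\dot{H}^{\sigma}},
\end{equation}
where $s_{c} = \frac{\gamma}{2} - 1 \in (0,1)$ is the critical exponent.

\begin{theorem}\label{local}
For $s > s_{c}$, $(\ref{H})$ is locally well-posed in $H^{s}(\R^{d})$, on an interval whose length depends only on $\| u_{0} \|_{H^{s}}$. For $s \geq 1$ the solution is global.
\end{theorem}

\noindent \emph{Proof:} This is proved in \cite{MXZ1}. $\Box$\vspace{3mm}

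\noindent The global statement comes from conservation of the mass $\| u(t) \|_{L^{2}}^{2}$ and of the energy
\begin{equation}
E(u) = \frac{1}{2} \int |\nabla u|^{2} dx + \frac{1}{4} \iint \frac{|u(x)|^{2} |u(y)|^{2}}{|x - y|^{\gamma}} dx dy.
\end{equation}
Solutions in $H^{1}$ scatter, see \cite{GV1}, \cite{Nak}, \cite{GV2}. The limiting cases $\gamma = 4$ and $\gamma = 2$, in which the critical norm is controlled by a conserved quantity, are treated in \cite{MXZ3} and \cite{MMRZ}.\vspace{3mm}

\noindent One expects global existence and scattering for all $s$ covered by theorem \ref{local}. Using the I-method and the interaction Morawetz estimate of \cite{CKSTT1}, \cite{CKSTT2}, Chae, Hong, Kim, and Yang \cite{CHKY} reached $s > \max(\frac{1}{2}, \frac{4(\gamma - 2)}{3 \gamma - 4})$ when $d = 3$. Miao, Xu, and Zhao \cite{MXZ2} improved this to $s > \frac{4(\gamma - 2)}{3 \gamma - 4}$ for $2 < \gamma < 3 \leq d$. For radial data, Miao, Xu, and Yang \cite{MXY} obtained $s > s_{c}$ when $d = 4$ and $3 < \gamma < 4$.\vspace{3mm}

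\noindent Our result covers the whole subcritical range.

\begin{theorem}\label{main}
Let $d \geq 3$, $2 < \gamma < \min(4,d)$, and $\frac{\gamma}{2} - 1 < s < 1$. Then $(\ref{H})$ is globally well-posed in $H^{s}(\R^{d})$. There are constants $C, \beta$ depending only on $d, \gamma, s$ such that
\begin{equation}\label{poly}
\sup_{t \in \R} \| u(t) \|_{H^{s}} \leq C (1 + \| u_{0} \|_{H^{s}})^{\beta},
\end{equation}
and there are $u_{\pm} \in H^{s}(\R^{d})$ with
\begin{equation}\label{scat}
\lim_{t \rightarrow \pm \infty} \| u(t) - e^{it \Delta} u_{\pm} \|_{H^{s}} = 0.
\end{equation}
\end{theorem}

\noindent \textbf{Remark:} When $d = 3$ and $\gamma = 5/2$, for instance, the threshold drops from $4/7$ to the scaling value $1/4$. The endpoint $s = s_{c}$ is not treated here.\vspace{3mm}

\noindent The proof shares two broad steps with that of Dodson \cite{D1} for the cubic equation on $\R^{3}$, which was motivated by Roy \cite{Roy}. First, the increment of a modified energy is bounded by a spacetime quantity that is quadratic in the high frequencies. Second, this quantity is shown not to grow with the length of the time interval. The reason is that the linear part of the solution obeys a global bound, while the nonlinear part gains a power of the frequency.

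In \cite{D1} this gain is used once. Dodson \cite{D2} later iterated such a gain for radial solutions, so as to beat any power of the frequency. Recently Su and Zhao \cite{SZ} reached $s > 1/2$ for the nonradial cubic equation on $\R^{3}$, by combining induction on frequency with a directional identity that pairs a high frequency wave with the low frequency energy. Wang \cite{W} obtained the analogous result for odd powers on $\R^{2}$. We borrow the pairing from \cite{SZ}. Its formulation with the momentum density and a smoothed energy source is close to \cite{W}, as is our modified energy. Bilinear estimates of this kind go back to \cite{PV}; see also \cite{IT}.\vspace{3mm}

\noindent Two difficulties are particular to $(\ref{H})$. The first is that the potential has long range when $\gamma \leq 3$. A bump of width $R$ and unit kinetic energy creates a potential of height $R^{2 - \gamma}$, so a wave crossing it at speed $K$ changes phase by $R^{3 - \gamma}/K$. This cannot be summed over large $R$, which obstructs comparison with $e^{it \Delta}$. We therefore keep the slowly varying part of the potential in the linear equation. We measure the linear and nonlinear parts through local conservation laws instead of Duhamel's formula, since these laws see only the gradient of a real potential. That gradient decays like $|x|^{-\gamma - 1}$, and the Morawetz estimate controls every kernel that decays faster than $|x|^{-3}$. This is why the method reaches all $\gamma > 2$. The second difficulty is that the energy flux is nonlocal. Lemma \ref{energyflux} shows that energy nevertheless moves slowly in an averaged sense.\vspace{3mm}

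\noindent $\S 2$ introduces a bilinear norm and proves a Morawetz estimate with errors. $\S 3$ contains the local estimate needed for scattering. The energy increment is bounded in $\S 4$, and the gain for the nonlinear part is turned into a recursive inequality in $\S 5$. In $\S 6$ this inequality is applied in finitely many layers to prove theorem \ref{main}.

\section{Preliminaries}
Fix $s \in (s_{c}, 1)$. Implicit constants depend only on $d$, $\gamma$, $s$, and never on the time interval. The letters $K, L, M, N$ denote dyadic numbers. Write
$$W(x) = |x|^{-\gamma}, \qquad V_{f} = W \ast |f|^{2}.$$

\noindent Take a smooth radial $\phi$ with $0 \leq \phi \leq 1$, equal to one for $|\xi| \leq 1$ and to zero for $|\xi| \geq 2$. Let $P_{\leq K}$ have symbol $\phi(\xi/K)$, and put $P_{> K} = 1 - P_{\leq K}$ and $P_{K} = P_{\leq K} - P_{\leq K/2}$. We abbreviate $f_{\leq K} = P_{\leq K} f$ and $f_{> K} = P_{> K} f$. Using a smooth partition of unity on the sphere, split
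$$P_{K} = \sum_{j = 1}^{d} P_{K,j}, \qquad |\xi_{j}| \sim K \text{ on the support of the symbol of } P_{K,j}.$$
We say that $f$ has frequency $\leq K$ if $\hat{f}$ is supported in $|\xi| \leq K$. Let $\Phi_{K}(x) = K^{d} \langle Kx \rangle^{-10d}$. If $f$ has frequency $\lesssim K$, then $\partial^{\alpha} f$ is the convolution of $f$ with a kernel of size $O(K^{|\alpha|} \Phi_{K})$, so
\begin{equation}\label{bern}
|\partial^{\alpha} f| \lesssim K^{|\alpha|} \Phi_{K} \ast |f|, \qquad |\partial^{\alpha} f|^{2} \lesssim K^{2|\alpha|} \Phi_{K} \ast |f|^{2}.
\end{equation}
We also fix a radial Schwartz function $\Theta \geq 0$ with integral one and frequency $\leq 2^{-12}$, which is positive on $|x| \leq 2$. The square of a suitable band-limited function will do. Set $\Theta_{K}(x) = K^{d} \Theta(Kx)$.\vspace{3mm}

\noindent Since $W$ is homogeneous and $P_{1} W$ is a Schwartz function,
\begin{equation}\label{ker}
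|\nabla P_{\leq M} W| \lesssim M^{\gamma + 1} \langle Mx \rangle^{-\gamma - 1}, \qquad |P_{M} W| \lesssim M^{\gamma - d} \Phi_{M}.
\end{equation}
The Hardy, Hardy-Littlewood-Sobolev, and Sobolev inequalities give
\begin{equation}\label{hardy}
\begin{gathered}
\| V_{f} \|_{L^{\infty}} \lesssim \| f \|_{\dot{H}^{\gamma/2}}^{2}, \qquad \int_{|y - x| \leq R} |f(y)|^{2} dy \lesssim R^{2} \| \nabla f \|_{L^{2}}^{2}, \\
\int V_{f} |f|^{2} dx \lesssim \| f \|_{\dot{H}^{s_{c}}}^{2} \| \nabla f \|_{L^{2}}^{2}.
\end{gathered}
\end{equation}
For large $N$ define the modified energy
\begin{equation}\label{modE}
\cE_{N}(u) = E(u_{\leq N}) + \sum_{K \geq N} \omega(K)^{2} \| P_{K} u \|_{L^{2}}^{2}, \qquad \omega(K) = \min(K, N^{1 - s} K^{s}).
\end{equation}
The weight $\omega$ plays the role of the symbol of $\nabla I$ in the I-method. Note that $K^{-s} \omega(K)$ is nondecreasing, and is at least one for $K \geq 1$.\vspace{3mm}

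\noindent \textbf{Strichartz Estimates:} Call $(q,r)$ admissible if $2 \leq q \leq \infty$ and $\frac{2}{q} + \frac{d}{r} = \frac{d}{2}$. Let $\| u \|_{S^{0}(J)}$ be the supremum of $\| u \|_{L_{t}^{q} L_{x}^{r}(J \times \R^{d})}$ over admissible pairs. By \cite{KT}, for $t_{0} \in J$ and admissible $(q,r)$,
\begin{equation}\label{str}
\| u \|_{S^{0}(J)} \lesssim \| u(t_{0}) \|_{L^{2}} + \| i u_{t} + \Delta u \|_{L_{t}^{q'} L_{x}^{r'}(J \times \R^{d})}.
\end{equation}

\noindent \textbf{A Bilinear Norm:} For functions on $J \times \R^{d}$ set
\begin{equation}
\begin{aligned}
B_{R,z}(f,g) &= \int_{J} \iint_{|x - y - z| \leq R} |f(t,x)|^{2} |g(t,y)|^{2} dx dy dt, \\
B(f,g)^{2} &= \sup_{R > 0, \, z \in \R^{d}} R^{-3} B_{R,z}(f,g).
\end{aligned}
\end{equation}
$B$ is symmetric, is a seminorm in each argument, and is unchanged when either argument is translated in space. In particular $B(k \ast f, g) \leq \| k \|_{L^{1}} B(f,g)$, which will be used without comment.

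\begin{lemma}\label{Blemma}
(a) If $|\Omega(x)| \leq M^{3} \langle Mx \rangle^{-3 - \epsilon}$ for some $\epsilon > 0$, then
$$\int_{J} \iint |\Omega(x - y)| \, |f_{1} f_{2}|(t,x) \, |g_{1} g_{2}|(t,y) \, dx dy dt \lesssim_{\epsilon} B(f_{1}, g_{1}) B(f_{2}, g_{2}).$$
(b) If $f$ has frequency $\leq 2L$, then restricting the supremum to $R \geq 1/L$ changes $B(f,g)$ by at most a constant factor. Also $\| f \|_{L_{t,x}^{4}}^{4} \lesssim L^{d - 3} B(f,f)^{2}$.

\noindent (c) $B(f,g)^{2} \lesssim B(f,f) B(g,g)$.
\end{lemma}

\noindent \emph{Proof:} For (a), bound $|\Omega|$ by $C \sum_{R} (MR)^{-\epsilon} R^{-3} 1_{|x| \leq R}$, summed over dyadic $R \geq 1/M$, and apply Cauchy-Schwarz.

For (b), let $R \leq 1/L$. Use $(\ref{bern})$ and $1_{|x| \leq R} \ast \Phi_{L} \lesssim R^{d} \Phi_{L}$, and cover $\R^{d}$ by balls of radius $1/L$. This gives $B_{R,z} \lesssim (RL)^{d} \sup_{z'} B_{1/L, z'}$, which suffices since $d \geq 3$. The $L^{4}$ bound follows from $(\ref{bern})$ and (a).

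For (c), let $Q$ run over the standard grid of cubes of side $R$, and put $\Sigma_{R}(f) = \int_{J} \sum_{Q} (\int_{Q} |f|^{2} dx)^{2} dt$. Then
\begin{equation}\label{cubes}
B_{R,z}(f,g) \lesssim \Sigma_{R}(f)^{1/2} \Sigma_{R}(g)^{1/2}, \qquad \Sigma_{R}(f) \leq B_{\sqrt{d} R, 0}(f,f). \qquad \Box
\end{equation}

\noindent \textbf{Local Conservation Laws:} Suppose $f \in C^{1}(J; H^{\infty})$ solves
\begin{equation}\label{forced}
i f_{t} + \Delta f = (\iota V_{f} + U) f + G, \qquad \iota \in \{ 0, 1 \},
\end{equation}
where $U$ is real, and bounded together with its spatial derivatives. Let $\rho = |f|^{2}$ and $p = \Im(\bar{f} \nabla f)$. Summing over repeated indices,
\begin{align}
\partial_{t} \rho + 2 \nabla \cdot p &= \sigma_{0}, \label{mass} \\
\partial_{t} p_{k} + 2 \partial_{l} \Re(\partial_{k} \bar{f} \partial_{l} f) - \tfrac{1}{2} \partial_{k} \Delta \rho &= -\iota \rho \, \partial_{k} V_{f} + \sigma_{1,k}, \label{mom}
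\end{align}
with the sources
\begin{equation}\label{sources}
\sigma_{0} = 2 \Im(\bar{f} G), \qquad \sigma_{1} = -\rho \nabla U + \Re(\bar{G} \nabla f - \bar{f} \nabla G).
\end{equation}
The potential $U$ enters only through $\nabla U$.\vspace{3mm}

\noindent \textbf{Interaction Morawetz Estimate:} We need the estimate of \cite{CKSTT2}, \cite{MXZ2}, \cite{GV2} with a smoothed weight and with errors.

\begin{theorem}\label{mor}
Let $f$ solve $(\ref{forced})$ and have frequency $\leq 2K$, and put $m = \| f \|_{L_{t}^{\infty} L_{x}^{2}}^{2}$. Then
\begin{equation}
B(f,f)^{2} \lesssim K m \big( m + \| \Theta_{K} \ast \sigma_{0} \|_{L_{t,x}^{1}} + K^{-1} \| \Theta_{K} \ast \sigma_{1} \|_{L_{t,x}^{1}} \big).
\end{equation}
\end{theorem}

\noindent \emph{Proof:} The weight $a = \Theta_{K} \ast |x|$ is even and convex, and $|\nabla a| \leq 1$. Let
$$\mathcal M(t) = \iint \nabla a(x - y) \cdot p(x) \rho(y) dx dy, \qquad |\mathcal M(t)| \lesssim K m^{2}.$$
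By $(\ref{mass})$ and $(\ref{mom})$, with $a$ evaluated at $x - y$,
\begin{align*}
\mathcal M'(t) = {} & \frac{1}{2} \iint (-\Delta^{2} a) \rho(x) \rho(y) + 2 \iint \partial_{k} \partial_{l} a \, \big[ \Re(\partial_{k} \bar{f} \partial_{l} f)(x) \rho(y) - p_{k}(x) p_{l}(y) \big] \\
& - \iota \iint \nabla a \cdot \nabla V_{f}(x) \rho(x) \rho(y) + \iint \nabla a \cdot \big[ \sigma_{1}(x) \rho(y) + p(x) \sigma_{0}(y) \big].
\end{align*}
The second term is nonnegative, by symmetry in $x, y$ and Cauchy-Schwarz. The third equals
$$\frac{\iota \gamma}{2} \iiint \big( \nabla a(x - y) - \nabla a(z - y) \big) \cdot \frac{x - z}{|x - z|^{\gamma + 2}} \rho(x) \rho(y) \rho(z),$$
as one sees by replacing $W$ with $(\epsilon^{2} + |x|^{2})^{-\gamma/2}$ and letting $\epsilon \rightarrow 0$. It is nonnegative by convexity. Since $\nabla a = \Theta_{K} \ast \frac{x}{|x|}$, the last term is $O(m \| \Theta_{K} \ast \sigma_{1} \|_{L_{x}^{1}} + K m \| \Theta_{K} \ast \sigma_{0} \|_{L_{x}^{1}})$.

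It remains to bound $B(f,f)^{2}$ by the time integral of the first term. By lemma \ref{Blemma}(b) and $(\ref{cubes})$, it suffices to bound $R^{-3} \Sigma_{R}(f)$ for dyadic $R \geq 1/K$. If $d \geq 4$, then $-\Delta^{2} a = c \, \Theta_{K} \ast |x|^{-3} \gtrsim R^{-3}$ on $|x| \leq \sqrt{d} R$. If $d = 3$, then $-\Delta^{2} a = 8 \pi \Theta_{K}$ controls $K^{3} \Sigma_{1/K}(f)$, and $\Sigma_{R}(f) \leq (RK)^{3} \Sigma_{1/K}(f)$ by Cauchy-Schwarz. $\Box$

\section{Local Well-posedness}
Here we show that the Strichartz norms stay bounded on an interval where the $H^{s}$ norm is bounded and the low frequencies are small in $L_{t,x}^{4}$. The argument is of the same type as in \cite{CKSTT2}, \cite{MXZ2}. Put
$$r_{0} = \frac{6d}{3d + 4 - 3 \gamma}, \qquad X = \| \langle \nabla \rangle^{s} u \|_{S^{0}(J)}.$$

\begin{lemma}\label{Zlemma}
There is $\vartheta \in (0,1)$ such that for all $M \geq 1$,
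\begin{equation}
\| u \|_{L_{t}^{6} L_{x}^{r_{0}}} \lesssim M^{s_{c} - s} X + M^{d/2} \| u_{\leq M} \|_{L_{t,x}^{4}}^{\vartheta} X^{1 - \vartheta}.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} The pair $(6, r_{1})$ with $r_{1} = \frac{6d}{3d - 2}$ is admissible, and $\frac{1}{r_{1}} - \frac{1}{r_{0}} = \frac{s_{c}}{d} > 0$. The Sobolev and Bernstein inequalities therefore bound $u_{> M}$ by the first term. For small $\vartheta$, choose an admissible $(q,r)$ with $\frac{1}{6} = \frac{\vartheta}{4} + \frac{1 - \vartheta}{q}$. Then $\frac{\vartheta}{4} + \frac{1 - \vartheta}{r} \rightarrow \frac{1}{r_{1}} > \frac{1}{r_{0}}$ as $\vartheta \rightarrow 0$. So the H{\"o}lder and Bernstein inequalities bound $u_{\leq M}$ by the second term. $\Box$

\begin{theorem}\label{lwp}
For each $\Gamma \geq 1$ there are $M$ and $\epsilon > 0$ with the following property. If $u \in C(J; H^{\infty})$ solves $(\ref{H})$ on a compact interval $J$, $\| u \|_{L_{t}^{\infty} H_{x}^{s}} \leq \Gamma$, and $\| u_{\leq M} \|_{L_{t,x}^{4}} \leq \epsilon$, then $X \lesssim \Gamma$.
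\end{theorem}

\noindent \emph{Proof:} The fractional product rule and the Hardy-Littlewood-Sobolev inequality give
\begin{equation}\label{nonlin}
\| \langle \nabla \rangle^{s} (V_{u} u) \|_{L_{t}^{3/2} L_{x}^{\frac{6d}{3d + 4}}} \lesssim \| u \|_{L_{t}^{6} L_{x}^{r_{0}}}^{2} \| \langle \nabla \rangle^{s} u \|_{L_{t}^{3} L_{x}^{\frac{6d}{3d - 4}}}.
\end{equation}
Here $V_{u}$ is placed in $L_{t}^{3} L_{x}^{3d/4}$, and $\langle \nabla \rangle^{s} V_{u}$ in $L_{t}^{2} L_{x}^{2d/\gamma}$. By $(\ref{str})$ and lemma \ref{Zlemma},
$$X \lesssim \Gamma + \big( M^{s_{c} - s} X + M^{d/2} \epsilon^{\vartheta} X^{1 - \vartheta} \big)^{2} X,$$
and the same holds on every subinterval. Choose $M$ large, then $\epsilon$ small, and argue by continuity. $\Box$

\section{Energy Increment}
Let $A$ be the least integer with $A \geq 1 + \frac{1}{s - s_{c}}$, let $N$ be large, and set $\mu = N^{-A}$. In this section and the next, $u \in C^{1}(J; H^{\infty})$ solves $(\ref{H})$ on a compact interval $J$, and
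\begin{equation}\label{hyp}
\| u(t) \|_{L^{2}} \leq \mu^{-1}, \qquad \cE_{N}(u(t)) \leq 1, \qquad t \in J.
\end{equation}
Write $V = V_{u}$, $u_{\mu} = P_{\leq \mu} u$, and $u_{K} = P_{K} u$ for $K > \mu$. Then
\begin{equation}\label{blocks}
\| u_{K} \|_{L_{t}^{\infty} L_{x}^{2}} \lesssim \omega(K)^{-1}, \qquad K \geq \mu.
\end{equation}
If $v = u_{\leq K}$ with $1 \leq K \leq N$, then
\begin{equation}\label{vbounds}
E(v) \lesssim 1, \qquad \| V_{v} \|_{L^{\infty}} \lesssim K^{\gamma - 2}, \qquad \| v \|_{L^{\infty}}^{2} \lesssim K^{d - 2}.
\end{equation}
Indeed, for $K < N$ we have $v = P_{\leq K} u_{\leq N}$, so $|v|^{2} \lesssim \Phi_{K} \ast |u_{\leq N}|^{2}$. This bounds the potential energy of $v$, because $W$ and $\hat{W}$ are both positive. The other two bounds follow from $(\ref{hardy})$ and Bernstein's inequality.\vspace{3mm}

\noindent The spacetime quantity that governs the increment is, for $K_{0} \geq 2$,
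\begin{equation}\label{Adef}
\cA(K_{0}) = \sup_{K \geq K_{0}, \ \mu \leq L \leq K} \frac{K \omega(K)^{2} \omega(L)^{2}}{L^{2}} B(u_{L}, u_{K})^{2}.
\end{equation}
It is nonincreasing in $K_{0}$. It is finite, since $u$ is smooth and
$$B(f,g)^{2} \lesssim |J| \sup_{t} \big( \| f \|_{L^{2} \cap L^{\infty}}^{2} \| g \|_{L^{2}}^{2} \big).$$

\begin{theorem}\label{incr}
Under $(\ref{hyp})$,
\begin{equation}
\sup_{t_{1}, t_{2} \in J} |\cE_{N}(u(t_{1})) - \cE_{N}(u(t_{2}))| \lesssim N^{-(s - s_{c})} \cA(2^{-14} N).
\end{equation}
\end{theorem}

\noindent \textbf{Remark:} As in \cite{D1}, the point of this form is that neither the length of $J$ nor a number of subintervals appears.\vspace{3mm}

\noindent We will prove more, namely $L_{t,x}^{1}$ bounds for the sources in the local conservation laws. For $K \geq 2^{15}$ these bounds are expressed through
\begin{equation}\label{Fdef}
\cF(K) = \cA(2^{-14} K) K^{\gamma - 3} b(K)^{2}, \qquad \text{where } b(M) = (\ln N) M^{1/2} \omega(M)^{-2}.
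\end{equation}
Since $\omega(K) \geq K^{s}$ and $\gamma - 2 = 2 s_{c}$,
\begin{equation}\label{gain}
\omega(K)^{2} \cF(K) \leq (\ln N)^{2} K^{-2(s - s_{c})} \cA(2^{-14} K).
\end{equation}
Since $M^{-s} \omega(M)$ is nondecreasing and $2s > \gamma - 2$,
\begin{equation}\label{Msum}
\sum_{M \geq K/8} M^{\gamma - 3} b(M)^{k} \lesssim K^{\gamma - 3} b(K)^{k}, \qquad k = 1, 2.
\end{equation}

\begin{lemma}\label{sum}
If $2 \leq M_{1} \leq M_{2}$ and $M_{1} \sim M_{2} \sim M$, then
$$B(u_{\leq M_{2}}, u_{> M_{1}}) + B(u, u_{\leq M_{2}} - u_{\leq M_{1}}) \lesssim \cA(M_{1})^{1/2} b(M).$$
\end{lemma}

\noindent \emph{Proof:} Expand into dyadic blocks. In each pair the smaller frequency $L$ is at most $M_{2}$, and the larger frequency $K$ exceeds $M_{1}$. So the left side is at most a constant times
$$\cA(M_{1})^{1/2} \sum_{\mu \leq L \leq M_{2}} \frac{L}{\omega(L)} \sum_{K > M_{1}} \frac{1}{K^{1/2} \omega(K)} \lesssim \cA(M_{1})^{1/2} (\ln N) \frac{M}{\omega(M)} \cdot \frac{1}{M^{1/2} \omega(M)}. \qquad \Box$$

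\noindent \textbf{The decomposition:} Fix $K \geq 2^{15}$, and abbreviate $\kappa = K/16$ and $\cA = \cA(2^{-14} K)$. Let $P$ be one of $P_{K}$, $P_{K,j}$, $P_{\leq K}$. Then
\begin{equation}\label{decomp}
(i \partial_{t} + \Delta - V_{\leq \kappa}) Pu = G_{1} + G_{2}, \qquad G_{1} = [P, V_{\leq \kappa}] u, \qquad G_{2} = P(V_{> \kappa} u).
\end{equation}
The left side is the linear part and the right side is the nonlinear part. When $P = P_{\leq K}$ we also write $v = u_{\leq K}$ and $G_{3} = -(P_{> \kappa} V_{v}) v$. Each $G_{i}$ has frequency $\leq 6K$. Define
$$\Lambda(G, f) = \sup_{z \in \R^{d}} \int_{J} \int |G(t,x)| |f(t, x + z)| dx dt.$$
Convolving either argument with $k \in L^{1}$ increases $\Lambda$ by at most the factor $\| k \|_{L^{1}}$.

\begin{lemma}\label{Glemma}
For every $f$ and $i = 1, 2, 3$,
\begin{equation}\label{G}
\Lambda(G_{i}, f) \lesssim K^{\gamma - 3} \cA^{1/2} b(K) B(u,f).
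\end{equation}
When $P = P_{\leq K}$ we also have
\begin{equation}\label{Glow}
\Lambda(P_{\leq \kappa/8} G_{i}, v) \lesssim \cF(K).
\end{equation}
\end{lemma}

\noindent \emph{Proof:} \textbf{The term $G_{1}$:} The potential $V_{\leq \kappa}$ has frequency $\leq K/8$, and the symbol of $P$ is constant on $|\xi| \leq K/2$ and on $|\xi| \geq 2K$. Hence $u$ may be replaced in $G_{1}$ by $\tilde{u}_{K} = u_{\leq 4K} - u_{\leq K/8}$. For the same reason $\hat{G}_{1}$ vanishes on $|\xi| < 3K/8$, so $(\ref{Glow})$ is trivial for $i = 1$. If $k$ is the kernel of $P$, then $\| |y| k \|_{L^{1}} \lesssim K^{-1}$ and
$$|G_{1}(x)| \leq \int_{0}^{1} \int |y| |k(y)| |\nabla V_{\leq \kappa}(x - \theta y)| |\tilde{u}_{K}(x - y)| dy d\theta.$$
By $(\ref{ker})$ and lemma \ref{Blemma}(a) with $\epsilon = \gamma - 2 > 0$,
\begin{equation}\label{longrange}
\int_{J} \int |\nabla V_{\leq \kappa}| |f_{1}| |f_{2}| dx dt \lesssim K^{\gamma - 2} B(u, f_{1}) B(u, f_{2}).
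\end{equation}
Apply this to translates of $\tilde{u}_{K}$ and $f$. Lemma \ref{sum} then gives $(\ref{G})$.\vspace{3mm}

\noindent \textbf{The term $G_{2}$:} Write $G_{2} = \sum_{M \geq K/8} P((P_{M} V) u)$. Since $P_{M} |u_{\leq M/8}|^{2} = 0$,
\begin{equation}\label{PMV}
|P_{M} V| \leq |P_{M} W| \ast \big( |u_{> M/8}| (|u| + |u_{\leq M/8}|) \big).
\end{equation}
The output has frequency $\leq 2K \leq 16M$, so the outer factor $u$ may be replaced by $u_{\leq 32M}$. In lemma \ref{Blemma}(a), pair this factor with $u_{> M/8}$. By $(\ref{ker})$ and lemma \ref{sum},
$$\Lambda(P((P_{M} V) u), f) \lesssim M^{\gamma - 3} B(u_{\leq 32M}, u_{> M/8}) B(u,f) \lesssim M^{\gamma - 3} \cA^{1/2} b(M) B(u,f).$$
Summing with $(\ref{Msum})$ gives $(\ref{G})$.

After $P_{\leq \kappa/8}$ is applied, the output has frequency $\leq M/8$. The outer factor may then be replaced by $\tilde{u}_{M} = u_{\leq 4M} - u_{\leq M/8}$. This time pair $v$ with $u_{> M/8}$:
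$$\Lambda(P_{\leq \kappa/8}((P_{M} V) u), v) \lesssim M^{\gamma - 3} B(\tilde{u}_{M}, u) B(v, u_{> M/8}) \lesssim M^{\gamma - 3} \cA \, b(M)^{2}.$$
We used that $v = P_{\leq K} u_{\leq 32M}$. Now $(\ref{Msum})$ gives $(\ref{Glow})$.\vspace{3mm}

\noindent \textbf{The term $G_{3}$:} Repeat the argument for $G_{2}$ with all three copies of $u$ replaced by $v$. Each projection of $v$ is $P_{\leq K}$ applied to the same projection of $u$, so the same bounds hold. $\Box$

\begin{lemma}\label{high}
Let $w = P_{K} u$ or $w = P_{K,j} u$. Then $w$ solves $(\ref{forced})$ with $\iota = 0$, $U = V_{\leq \kappa}$, $G = G_{1} + G_{2}$, and its sources satisfy
\begin{equation}
\| \sigma_{0} \|_{L_{t,x}^{1}} + K^{-1} \| \sigma_{1} \|_{L_{t,x}^{1}} \lesssim \cF(K).
\end{equation}
\end{lemma}

\noindent \emph{Proof:} By lemma \ref{sum}, $B(u,w) \lesssim \cA^{1/2} b(K)$. So $(\ref{G})$ gives $\Lambda(G, w) \lesssim \cF(K)$, and by $(\ref{bern})$ a derivative on $G$ or $w$ costs a factor $K$. The term $|w|^{2} \nabla U$ is handled by $(\ref{longrange})$. $\Box$\vspace{3mm}

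\noindent We turn to $v = u_{\leq K}$ with $K \leq N$. By $(\ref{decomp})$, it solves $(\ref{forced})$ with
\begin{equation}\label{veq}
\iota = 1, \qquad U = P_{\leq \kappa}(V - V_{v}), \qquad G = G_{1} + G_{2} + G_{3}.
\end{equation}
Let $\rho$, $p$, $\sigma_{0}$, $\sigma_{1}$ refer to $v$, and let $e = |\nabla v|^{2} + \frac{1}{2} V_{v} \rho$, so that $\int e \, dx = 2E(v)$. The equation gives
$$\partial_{t} |\nabla v|^{2} + 2 \nabla \cdot \Im(\partial_{k} \bar{v} \nabla \partial_{k} v) = -2 \nabla (V_{v} + U) \cdot p + 2 \Im(\nabla \bar{v} \cdot \nabla G).$$
Add $\partial_{t} (\frac{1}{2} V_{v} \rho)$, computed from $(\ref{mass})$. Since $\rho$ and $p$ have frequency $\leq 4K$, $W$ acts on them as the smooth even kernel $\tilde{W} = P_{\leq 4K} W$. We obtain
\begin{equation}\label{energy}
\partial_{t} e + \nabla \cdot \big( 2 \Im(\partial_{k} \bar{v} \nabla \partial_{k} v) + V_{v} p \big) + \int h(x,y) dy = \sigma_{2},
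\end{equation}
where
\begin{align}
h(x,y) &= \nabla \tilde{W}(x - y) \cdot \big( p(x) \rho(y) + \rho(x) p(y) \big) = -h(y,x), \label{hdef} \\
\sigma_{2} &= -2 \nabla U \cdot p + 2 \Im(\nabla \bar{v} \cdot \nabla G) + \tfrac{1}{2} V_{v} \sigma_{0} + \tfrac{1}{2} \rho \, (W \ast \sigma_{0}). \label{s2}
\end{align}

\begin{lemma}\label{low}
For $v = u_{\leq K}$ with $2^{15} \leq K \leq N$,
\begin{equation}
\| \Theta_{K} \ast \sigma_{k} \|_{L_{t,x}^{1}} \lesssim K^{k} \cF(K), \qquad k = 0, 1, 2.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} The convolution with $\Theta_{K}$ removes the terms that have only one high frequency factor. There are three kinds of terms.\vspace{3mm}

\noindent \textbf{Case 1, terms containing $U$:} Let $g = u_{> K/8}$. The product $\bar{u}_{\leq K/8} P_{> K} g$ has Fourier support in $|\xi| \geq 3K/4$, so
$$U = (P_{\leq \kappa} W) \ast (|g|^{2} - |P_{\leq K} g|^{2}).$$
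By $(\ref{ker})$ and lemmas \ref{Blemma}(a) and \ref{sum},
$$\| \rho \nabla U \|_{L_{t,x}^{1}} + K^{-1} \| p \cdot \nabla U \|_{L_{t,x}^{1}} \lesssim K^{\gamma - 2} B(v,g)^{2} \lesssim K \cF(K).$$

\noindent \textbf{Case 2, products of $v$ and $G$:} If $2^{-14} K \leq M \leq K$, then $v_{> M} = P_{\leq K}(u_{\leq 2K} - u_{\leq M})$. So lemma \ref{sum} and $(\ref{G})$ give
\begin{equation}\label{Gvhigh}
\Lambda(G, v_{> M}) \lesssim \cF(K).
\end{equation}
Let $\Pi = P_{\leq \kappa/64}$, and note that $\Theta_{K} \ast \Pi F = \Theta_{K} \ast F$ for every $F$. The operator $\Pi$ annihilates the product of $\bar{v}_{\leq \kappa/32}$ and $P_{> \kappa/8} G$, and likewise for their derivatives. Therefore, by $(\ref{Glow})$ and $(\ref{Gvhigh})$, for $|\alpha|, |\alpha'| \leq 1$,
\begin{equation}\label{Pi}
\begin{aligned}
\| \Pi(\partial^{\alpha} \bar{v} \, \partial^{\alpha'} G) \|_{L_{t,x}^{1}} &\lesssim K^{|\alpha| + |\alpha'|} \big( \Lambda(P_{\leq \kappa/8} G, v) + \Lambda(G, v_{> \kappa/32}) \big) \\
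&\lesssim K^{|\alpha| + |\alpha'|} \cF(K).
\end{aligned}
\end{equation}
Cases 1 and 2 cover $\sigma_{0}$, $\sigma_{1}$, and the first two terms of $(\ref{s2})$.\vspace{3mm}

\noindent \textbf{Case 3, the last two terms of $(\ref{s2})$:} Write $\sigma_{0} = \Pi \sigma_{0} + \sigma_{0}'$. By Fubini's theorem, $(\ref{vbounds})$, and $(\ref{Pi})$, the contribution of $\Pi \sigma_{0}$ is at most
$$\| V_{v} \|_{L_{t,x}^{\infty}} \| \Pi \sigma_{0} \|_{L_{t,x}^{1}} \lesssim K^{\gamma - 2} \cF(K).$$
The function $\sigma_{0}'$ has Fourier support in $\kappa/64 \leq |\xi| \leq 8K$, while $\Theta_{K}$ has frequency $\leq \kappa/256$. So in its contribution we may replace $\rho$, both where it appears explicitly and inside $V_{v}$, by
$$P_{> \kappa/256} \rho = P_{> \kappa/256} (|v|^{2} - |v_{\leq M}|^{2}), \qquad M = 2^{-14} K.$$
Now $W$ acts only on frequencies $\sim K$, and hence as a kernel with $L^{1}$ norm $O(K^{\gamma - d})$. By $(\ref{vbounds})$ and $(\ref{Gvhigh})$, this contribution is at most a constant times
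$$K^{\gamma - d} \| v \|_{L_{t,x}^{\infty}}^{2} \Lambda(G, v_{> M}) \lesssim K^{\gamma - 2} \cF(K).$$
As $\gamma - 2 < 2$, the lemma follows. $\Box$\vspace{3mm}

\noindent \emph{Proof of theorem \ref{incr}:} Integrate $(\ref{energy})$ in $x$ with $K = N$. Since $h$ is antisymmetric,
$$2 \frac{d}{dt} E(u_{\leq N}) = \int \sigma_{2} \, dx = \int \Theta_{N} \ast \sigma_{2} \, dx.$$
By lemma \ref{low}, $E(u_{\leq N})$ changes by $O(N^{2} \cF(N))$ on $J$. By $(\ref{mass})$ and lemma \ref{high}, $\| u_{K} \|_{L^{2}}^{2}$ changes by $O(\cF(K))$. So $\cE_{N}$ changes by $O(\sum_{K \geq N} \omega(K)^{2} \cF(K))$, and $(\ref{gain})$ finishes the proof. $\Box$

\section{A Smoothing Estimate}
We now estimate $\cA$ itself. The linear part of $(\ref{decomp})$ contributes $O(1)$, however long $J$ is. The sources contribute a term that is smaller by a power of the frequency.\vspace{3mm}

\noindent Fix a direction $j$. For a function $F$ on $\R^{d}$, let $\cR F(\zeta)$ be its integral over the hyperplane $x_{j} = \zeta$. Then $\cR(F_{1} \ast F_{2}) = \cR F_{1} \ast \cR F_{2}$. Put
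$$\Psi_{L}(\zeta) = L \langle L \zeta \rangle^{-\gamma/2}.$$
Since $\gamma > 2$, $\| \Psi_{L} \|_{L^{1}(\R)} \lesssim 1$. Also $\cR \Phi_{L} \lesssim \Psi_{L}$.

Call $n(t, \zeta) \geq 0$ a \emph{density of speed $L$ with source $\sigma$} if $n \in L_{t}^{\infty} L_{\zeta}^{1}$ has frequency $\leq 8L$ and
\begin{equation}\label{speed}
\partial_{t} n + \partial_{\zeta} q = \sigma, \qquad |q| \leq C_{0} L \, \Psi_{L} \ast n.
\end{equation}
Here $C_{0} = C_{0}(d, \gamma)$ is a constant large enough for the two examples below. Define
$$Y_{n}(w) = \sup_{\zeta_{0} \in \R} \int_{J} \int n(t, x_{j} + \zeta_{0}) |w(t,x)|^{2} dx dt.$$
A ball of radius $R$ lies in a slab of width $2R$. So by lemma \ref{Blemma}(b), if $f$ has frequency $\leq 2L$,
\begin{equation}\label{slab}
B(f,w)^{2} \lesssim L^{2} \, Y_{\cR |f|^{2}}(w).
\end{equation}
The next lemma is our version of the directional estimates in \cite{SZ}, \cite{W}.

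\begin{lemma}\label{dir}
There is a dyadic $c_{\ast} \in (0,1)$ with the following property. Let $w = P_{K,j} u$ with $K \geq 2^{15}$, and let $n$ be a density of speed $L \leq c_{\ast} K$ with source $\sigma$. Then
\begin{equation}
Y_{n}(w) \lesssim \frac{1}{K \omega(K)^{2}} \big( \| n \|_{L_{t}^{\infty} L_{\zeta}^{1}} + \| \sigma \|_{L_{t,\zeta}^{1}} \big) + \frac{\cF(K)}{K} \| n \|_{L_{t}^{\infty} L_{\zeta}^{1}}.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} Let $p$ and $\sigma_{1}$ refer to $w$. Put $H(t, \zeta) = \int_{-\infty}^{\zeta} n(t, \zeta') d\zeta'$ and
$$\mathcal M(t) = \int H(t, x_{j} + \zeta_{0}) p_{j}(t,x) dx.$$
By $(\ref{mom})$ and $(\ref{speed})$, with no summation in $j$,
$$\mathcal M'(t) = \int \Big( 2 n |\partial_{j} w|^{2} - \frac{1}{2} (\partial_{\zeta}^{2} n) |w|^{2} - q p_{j} + H \sigma_{1,j} + p_{j} \int_{-\infty}^{x_{j} + \zeta_{0}} \sigma \, d\zeta \Big) dx,$$
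where $n$, $q$, $H$ are evaluated at $x_{j} + \zeta_{0}$. By $(\ref{blocks})$, $\| p \|_{L_{t}^{\infty} L_{x}^{1}} \lesssim K \omega(K)^{-2}$. By the frequency support of $n$, $|\partial_{\zeta}^{2} n| \lesssim L^{2} \Psi_{L} \ast n$. Integrate in time, use lemma \ref{high}, and take the supremum over $\zeta_{0}$:
\begin{align*}
Y_{n}(\partial_{j} w) \lesssim {} & L^{2} Y_{n}(w) + L \, Y_{n}(w)^{1/2} Y_{n}(\partial_{j} w)^{1/2} \\
& + K \omega(K)^{-2} \big( \| n \|_{L_{t}^{\infty} L_{\zeta}^{1}} + \| \sigma \|_{L_{t,\zeta}^{1}} \big) + K \cF(K) \| n \|_{L_{t}^{\infty} L_{\zeta}^{1}}.
\end{align*}
Since $|\xi_{j}| \sim K$ on the support of $\hat{w}$, $w$ is the convolution of $\partial_{j} w$ with a kernel of $L^{1}$ norm $O(K^{-1})$. Thus $Y_{n}(w) \lesssim K^{-2} Y_{n}(\partial_{j} w)$. Both quantities are finite, so for small $c_{\ast}$ the first two terms can be absorbed. $\Box$\vspace{3mm}

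\noindent The first example is the mass of a dyadic block. For $L \geq 2^{15}$, $(\ref{mass})$, $(\ref{bern})$, $(\ref{blocks})$, and lemma \ref{high} show that $n = \cR |u_{L}|^{2}$ is a density of speed $L$, with
\begin{equation}\label{massdens}
\| n \|_{L_{t}^{\infty} L_{\zeta}^{1}} \lesssim \omega(L)^{-2}, \qquad \| \sigma \|_{L_{t,\zeta}^{1}} \lesssim \cF(L).
\end{equation}
The second example is the energy of the low frequencies.

\begin{lemma}\label{energyflux}
Let $v = u_{\leq L}$ with $2^{15} \leq L \leq N$, and let $e_{\mu} = e + \mu^{2} \rho$. Then $n = \cR(\Theta_{L} \ast e_{\mu})$ is a density of speed $L$, with
\begin{equation}
\| n \|_{L_{t}^{\infty} L_{\zeta}^{1}} \lesssim 1, \qquad \| \sigma \|_{L_{t,\zeta}^{1}} \lesssim L^{2} \cF(L).
\end{equation}
\end{lemma}

\noindent \emph{Proof:} The bound on $n$ follows from $(\ref{hyp})$ and $(\ref{vbounds})$. Integrate $(\ref{energy})$ and $(\ref{mass})$ over the half space $x_{j} < \zeta$. By the antisymmetry of $h$,
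$$\partial_{t} \cR e_{\mu} + \partial_{\zeta}(q_{1} + q_{2}) = \cR(\sigma_{2} + \mu^{2} \sigma_{0}),$$
where
$$q_{1} = \cR \big( 2 \Im(\nabla \bar{v} \cdot \partial_{j} \nabla v) + V_{v} p_{j} + 2 \mu^{2} p_{j} \big), \qquad q_{2}(\zeta) = \iint_{x_{j} < \zeta < y_{j}} h(x,y) dx dy.$$
We claim that
\begin{equation}\label{claim}
|q_{1}| + |q_{2}| \lesssim L \, \Psi_{L} \ast \cR e_{\mu}.
\end{equation}
Convolving with $\cR \Theta_{L} \geq 0$ then gives $(\ref{speed})$, and lemma \ref{low} gives the bound on the source.\vspace{3mm}

\noindent \textbf{The local flux:} We have
\begin{equation}\label{pV}
V_{v}^{1/2} |p| \leq |\nabla v| (V_{v} \rho)^{1/2} \lesssim e.
\end{equation}
Also $V_{v}^{1/2} \lesssim L$ by $(\ref{vbounds})$, and $\mu^{2} |p| \leq \mu e_{\mu}$. By $(\ref{bern})$, $|\nabla v| |\nabla^{2} v| \lesssim L \Phi_{L} \ast |\nabla v|^{2}$. Finally $e_{\mu} \lesssim \Phi_{L} \ast e_{\mu}$, because $e_{\mu}$ is nonnegative and has frequency $\leq 8L$. This proves $(\ref{claim})$ for $q_{1}$.\vspace{3mm}

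\noindent \textbf{The nonlocal flux:} If $x$ and $y$ lie on opposite sides of the hyperplane, then $|x - y| \geq |x_{j} - \zeta|$. Let $R_{0} = \max(|x_{j} - \zeta|, 1/L)$ and $m_{R}(x) = \int_{|y - x| \leq 2R} \rho(y) dy$. By $(\ref{hdef})$ and $(\ref{ker})$,
$$|q_{2}(\zeta)| \lesssim \int |p(x)| \sum_{R = R_{0}, 2R_{0}, 4R_{0}, \ldots} R^{-\gamma - 1} m_{R}(x) \, dx.$$
There are two bounds for $m_{R}$. The definition of $V_{v}$ gives $m_{R}(x) \lesssim R^{\gamma} V_{v}(x)$, and $(\ref{hardy})$ gives $m_{R}(x) \lesssim R^{2}$. Their geometric mean yields
$$R^{-\gamma - 1} m_{R}(x) \lesssim R^{-\gamma/2} V_{v}(x)^{1/2}.$$
Therefore, by $(\ref{pV})$,
$$|q_{2}(\zeta)| \lesssim \int e(x) \max(|x_{j} - \zeta|, 1/L)^{-\gamma/2} dx \lesssim L^{\gamma/2 - 1} (\Psi_{L} \ast \cR e)(\zeta).$$
Since $\gamma < 4$, this proves $(\ref{claim})$. $\Box$

\begin{theorem}\label{smooth}
Let $c = 2^{-14} c_{\ast}$ and $\delta = (s - s_{c})/2$. Under $(\ref{hyp})$, if $c^{-1} N^{1/2} \leq K_{0} \leq N$, then
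\begin{equation}\label{rec}
\cA(K_{0}) \lesssim 1 + N^{-\delta} \cA(c K_{0}).
\end{equation}
\end{theorem}

\noindent \emph{Proof:} Put $L_{0} = c_{\ast} K_{0}$ and $\theta = N^{-\delta} \cA(c K_{0})$. Since $L_{0} \geq N^{1/2}$, $(\ref{gain})$ gives
\begin{equation}\label{theta}
\cF(M) \lesssim \theta \, \omega(M)^{-2}, \qquad M \geq L_{0}.
\end{equation}
Let $K \geq K_{0}$ and $\mu \leq L \leq K$. We must prove
\begin{equation}\label{goal}
B(u_{L}, u_{K})^{2} \lesssim (1 + \theta) \frac{L^{2}}{K \omega(L)^{2} \omega(K)^{2}}.
\end{equation}
In the first two cases it is enough to do this with $w = P_{K,j} u$ in place of $u_{K}$, for each $j$.\vspace{3mm}

\noindent \textbf{Case 1, $L < L_{0}$:} Here $\omega(L) = L$. Let $v = u_{\leq L_{0}}$, and let $n$ be the density of lemma \ref{energyflux}. Its speed is $L_{0} \leq c_{\ast} K$. If $L > \mu$, then $L u_{L}$ is the convolution of $\nabla v$ with a kernel of size $O(\Phi_{L})$. If $L = \mu$, the same is true with $\mu v$ in place of $\nabla v$. Since $\Phi_{L} \lesssim \Phi_{L} \ast \Theta_{L_{0}}$, in both situations
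$$L^{2} |u_{L}|^{2} \lesssim \Phi_{L} \ast \Theta_{L_{0}} \ast e_{\mu}.$$
By $(\ref{slab})$, lemmas \ref{dir} and \ref{energyflux}, and $(\ref{theta})$,
$$B(u_{L}, w)^{2} \lesssim Y_{n}(w) \lesssim \frac{1 + L_{0}^{2} \cF(L_{0})}{K \omega(K)^{2}} + \frac{\cF(K)}{K} \lesssim \frac{1 + \theta}{K \omega(K)^{2}}.$$

\noindent \textbf{Case 2, $L_{0} \leq L \leq c_{\ast} K$:} Take $n = \cR |u_{L}|^{2}$. By $(\ref{slab})$, lemma \ref{dir}, and $(\ref{massdens})$,
$$B(u_{L}, w)^{2} \lesssim \frac{L^{2}}{K} \Big( \frac{\omega(L)^{-2} + \cF(L)}{\omega(K)^{2}} + \frac{\cF(K)}{\omega(L)^{2}} \Big).$$
Together with $(\ref{theta})$ this gives $(\ref{goal})$.\vspace{3mm}

\noindent \textbf{Case 3, $c_{\ast} K < L \leq K$:} For $M = L$ and $M = K$, theorem \ref{mor}, lemma \ref{high}, and $(\ref{theta})$ give
$$B(u_{M}, u_{M})^{2} \lesssim (1 + \theta) M \omega(M)^{-4}.$$
Since $L \sim K$, $(\ref{goal})$ follows from lemma \ref{Blemma}(c). $\Box$

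\section{Multi-Layer Decomposition}
One application of theorem \ref{smooth} gains $N^{-\delta}$, while the Morawetz estimate loses a much larger power of $N$. We make up the difference by using many layers in frequency, where \cite{D1} uses two layers in time.

\begin{theorem}\label{layers}
There is $N_{0}(d, \gamma, s)$ such that if $N \geq N_{0}$ and $(\ref{hyp})$ holds, then
\begin{equation}
\cA(2^{-14} N) \lesssim 1, \qquad B(u_{\leq N}, u_{\leq N})^{2} \lesssim N^{4A + 1}.
\end{equation}
\end{theorem}

\noindent \emph{Proof:} Let $K_{1} = 2^{-14} N$ and $v = u_{\leq N}$. Apply theorem \ref{mor} to $v$, using $(\ref{veq})$, lemma \ref{low}, and $(\ref{gain})$. This gives
\begin{equation}\label{Bvv}
B(v,v)^{2} \lesssim N \mu^{-2} (\mu^{-2} + \cF(N)) \lesssim N^{4A + 1} (1 + \cA(K_{1})).
\end{equation}
If $L \leq K < K_{1}$, then $u_{L}$ and $u_{K}$ are Littlewood-Paley projections of $v$, and the weight in $(\ref{Adef})$ is at most $N^{3}$. Hence
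\begin{equation}\label{base}
\cA(2) \lesssim \cA(K_{1}) + N^{3} B(v,v)^{2} \lesssim N^{4A + 4} (1 + \cA(K_{1})).
\end{equation}
Fix an integer $k$ with $k \delta \geq 4A + 5$. It depends only on $\gamma$ and $s$, so $c^{k} K_{1} \geq N^{1/2}$ once $N$ is large. Apply $(\ref{rec})$ with $K_{0} = K_{1}, c K_{1}, \ldots, c^{k - 1} K_{1}$, and then $(\ref{base})$:
$$\cA(K_{1}) \lesssim 1 + N^{-k \delta} \cA(c^{k} K_{1}) \lesssim 1 + N^{-1} \cA(K_{1}).$$
Since $\cA(K_{1})$ is finite, the last term can be absorbed for large $N$. The second bound then follows from $(\ref{Bvv})$. $\Box$\vspace{3mm}

\noindent \emph{Proof of theorem \ref{main}:} Suppose first that $u_{0} \in H^{\infty}$. By theorem \ref{local} the solution is global and smooth. Let $\Gamma \geq 1 + \| u_{0} \|_{H^{s}}$. By time reversal it suffices to consider $t \geq 0$.

Rescale by $(\ref{scale})$ with $\lambda = N^{1/(s - s_{c})}$, so that $\| u^{\lambda}(0) \|_{\dot{H}^{s}} \leq \Gamma/N$. By $(\ref{hardy})$ and $(\ref{modE})$,
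$$\cE_{N}(u^{\lambda}(0)) \lesssim (1 + \| u_{0} \|_{\dot{H}^{s_{c}}}^{2}) N^{2 - 2s} \| u^{\lambda}(0) \|_{\dot{H}^{s}}^{2} \lesssim \Gamma^{4} N^{-2s}.$$
Choose $N \sim C_{1} \Gamma^{2/s}$, with $C_{1}(d, \gamma, s)$ large. Then $N \geq \max(N_{0}, \Gamma)$ and $\cE_{N}(u^{\lambda}(0)) \leq \frac{1}{2}$. By conservation of mass,
$$\| u^{\lambda}(t) \|_{L^{2}} \leq \lambda^{s_{c}} \Gamma \leq N^{A} = \mu^{-1}.$$
If $\cE_{N}(u^{\lambda}(t)) \leq 1$ on $J = [0,T]$, then $(\ref{hyp})$ holds for $u^{\lambda}$. Theorems \ref{incr} and \ref{layers} then give
$$\sup_{t \in J} \cE_{N}(u^{\lambda}(t)) \leq \frac{1}{2} + C N^{-(s - s_{c})} \leq \frac{3}{4}.$$
Since $\cE_{N}(u^{\lambda}(t))$ is continuous in $t$, $(\ref{hyp})$ holds on $[0,T]$ for every $T$. In particular $\| u^{\lambda}(t) \|_{H^{s}} \lesssim N^{A}$. Undoing the scaling,
\begin{equation}\label{unif}
\sup_{t} \| u(t) \|_{H^{s}} \lesssim N^{A + 1} \lesssim \Gamma^{2(A + 1)/s}.
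\end{equation}

\noindent Next we bound the Strichartz norms. By theorem \ref{layers}, $B(u_{K}^{\lambda}, u_{K}^{\lambda})^{2} \lesssim K \omega(K)^{-4}$ for $K \geq N$, and $B(u_{\leq N}^{\lambda}, u_{\leq N}^{\lambda})^{2} \lesssim N^{4A + 1}$. These bounds are uniform in $T$. Applying lemma \ref{Blemma}(b) and rescaling, we find that for every $M$,
$$\| u_{\leq M} \|_{L_{t,x}^{4}(\R \times \R^{d})} \leq C(\Gamma, M).$$
Take the $M$ and $\epsilon$ that theorem \ref{lwp} associates with the bound $(\ref{unif})$. Divide $\R$ into at most $C(\Gamma)$ intervals, on each of which $\| u_{\leq M} \|_{L_{t,x}^{4}} \leq \epsilon$. Theorem \ref{lwp} applies on every compact subinterval of these, and summing gives
\begin{equation}\label{global}
\| \langle \nabla \rangle^{s} u \|_{S^{0}(\R)} \leq C(\Gamma).
\end{equation}

\noindent Now let $u_{0} \in H^{s}$ be arbitrary, and approximate it by $P_{\leq K} u_{0}$. The bounds $(\ref{unif})$ and $(\ref{global})$ hold for the corresponding solutions, uniformly in $K$. By theorem \ref{local} these solutions converge to $u$ in $C_{t} H^{s}$ on compact subintervals of its lifespan. So $(\ref{unif})$ holds for $u$, which shows that $u$ is global and proves $(\ref{poly})$. Continuous dependence on compact time intervals follows by iterating theorem \ref{local}. The bound $(\ref{global})$ passes to the limit by weak lower semicontinuity.

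Finally, by $(\ref{global})$, lemma \ref{Zlemma} with $M = 1$ (or Sobolev embedding), and $(\ref{nonlin})$,
$$\langle \nabla \rangle^{s} (V_{u} u) \in L_{t}^{3/2} L_{x}^{\frac{6d}{3d + 4}}(\R \times \R^{d}).$$
By $(\ref{str})$, the integrals in
$$u_{\pm} = u_{0} - i \int_{0}^{\pm \infty} e^{-i \tau \Delta} (V_{u} u)(\tau) d\tau$$
converge in $H^{s}$, and Duhamel's formula gives $(\ref{scat})$. $\Box$

\end{document}
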